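\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Exp}{Exp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Local rigidity in low regularity]{Local rigidity of higher rank affine actions on compact homogeneous spaces in low regularity}
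\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\ZZ^k\times\RR^l$ act by affine maps, without rank one factors, on a compact homogeneous or double coset space of an arbitrary connected Lie group. We prove that, for every $s>1$, each smooth action that is $C^s$ close to it is smoothly conjugate to an affine action. Earlier results on general partially hyperbolic actions needed closeness of high order, and were limited to nilmanifolds and to certain (twisted) symmetric space examples. For a perturbation of class $C^r$ the conjugacy is $C^t$ for every $t<r$. Examples show that one can take neither $t=r$ nor $r=s=1$. The proof combines exponential mixing, which we establish in this generality, with a KAM scheme whose loss of derivatives is arbitrarily small.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Abelian affine actions}
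Let $G$ be a connected Lie group of dimension $d\geq1$ with Lie algebra $\g$, let $\Gamma$ be a cocompact lattice, and give $\M=G/\Gamma$ its Haar probability measure. A map of $\M$ is \emph{affine} if it has the form $z(x\Gamma)=g\sigma(x)\Gamma$, where $g\in G$ and $\sigma$ is an automorphism of $G$ with $\sigma(\Gamma)=\Gamma$. Its \emph{linear part} $dz=\Ad_g\circ\, d\sigma$ satisfies
\[
z(\exp(Y)x)=\exp(dz\,Y)z(x),\qquad Y\in\g,\ x\in\M .
\]
Let $\alpha_A=(\alpha_a)_{a\in A}$ be a continuous action of $A=\ZZ^k\times\RR^l$ on $\M$ by affine maps. Let $L\subset G$ be a compact subgroup that acts freely on $\M$ and commutes with $\alpha_A$. The induced action on $\X=L\backslash\M$ is also denoted by $\alpha_A$ and called an \emph{affine action}. Dividing $G$ by a central torus contained in $L$ does not change $\X$, so we assume that $\mathfrak l=\mathrm{Lie}(L)$ meets the center of $\g$ trivially.

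There is an invariant splitting $\g=\bigoplus_\chi\g_\chi$, indexed by homomorphisms $\chi:A\to\RR$, such that the eigenvalues of $d\alpha_a$ on $\g_\chi$ have modulus $e^{\chi(a)}$. These $\chi$ are the \emph{Lyapunov functionals}. We make no assumption on $\g_0$, on Jordan blocks or on accessibility.

\subsection{Rigidity of actions and related notions}
For real $r\geq1$, a \emph{$C^r$ action} is a continuous action by $C^r$ diffeomorphisms whose $C^r$ norms are bounded on compact subsets of $A$. A $C^\infty$ action is one that is $C^r$ for all $r$. Closeness of actions is measured on a compact symmetric generating set $E\subset A$. We call $\alpha_A$ \emph{$C^{r,s,t}$ locally rigid} if every $C^r$ action that is sufficiently $C^s$ close to it is $C^t$ conjugate to an affine action $\beta_a=q(a)\alpha_a$, with $q(a)$ in the centralizer $Z(L)$ of $L$.

\begin{definition}\label{de:rank}
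The action $\alpha_A$ \emph{has a rank one factor} if $G$ has a connected normal subgroup $N$, with $d\alpha_A$-invariant Lie algebra $\mathfrak n$, such that $N\Gamma$ is not dense in $G$ and the Lyapunov functionals on $\g/\mathfrak n$ span a space of dimension at most one. The factor in question is $G/\overline{N\Gamma}$.
\end{definition}

\subsection{History and motivation}
Katok and Spatzier \cite{KS2} proved $C^{\infty,1,\infty}$ local rigidity of the standard higher rank Anosov actions. On nilmanifolds the Anosov case is now understood globally \cite{FKS,RHW}. For partially hyperbolic actions there are two methods.

The geometric method of Damjanovi\'c and Katok \cite{DK2}, developed further by Vinhage and Wang \cite{VW}, handles $C^1$ small perturbations. It depends on accessibility and on algebraic information about $G$. Sandfeldt \cite{San} has a global theorem for certain actions with one-dimensional center on nilmanifolds.

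The KAM method needs no accessibility. Damjanovi\'c and Katok \cite{DK1} used it to prove $C^{\infty,\ell,\infty}$ local rigidity of actions by toral automorphisms without rank one factors, for a large $\ell$ depending on the action. Spatzier and Yang \cite{SY} proposed exponential mixing as a substitute for Fourier series on nilmanifolds. The most general results that we know are due to Wang \cite{W}. They give $C^{\infty,\ell,\infty}$ local rigidity, again for a large $\ell$, for automorphisms of nilmanifolds and for translations on quotients of $S$ or $S\ltimes_\rho V$. Here $S$ is semisimple with finite center and no compact factors, its lattice is irreducible, $V$ is nilpotent, and $\rho$ is \emph{excellent}. Excellence means that neither $S$, nor any simple factor of $S$ of type $SO(n,1)$ or $SU(n,1)$, fixes a nonzero vector in $V/[V,V]$. Whether the condition on simple factors is needed is left open in \cite{W}.

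\subsection{Results of the paper}
We remove all the restrictions on the space, and replace $\ell$ by any number greater than $1$.

\begin{theorem}\label{th:main}
Suppose $\alpha_A$ has no rank one factors. For every $s>1$ and $K>0$ there is $\varepsilon>0$ with the following property. Let $s\leq r\leq\infty$, and let $\tilde\alpha_A$ be a $C^r$ action on $\X$ with
\begin{equation}\label{eq:close}
\norm{\tilde\alpha_a}_{C^s}\leq K,\qquad d_{C^0}(\tilde\alpha_a,\alpha_a)\leq\varepsilon\qquad\text{for all }a\in E.
\end{equation}
Then there are an affine action $\beta_a=q(a)\alpha_a$, $q(a)\in Z(L)$, and a diffeomorphism $h$ of $\X$, of class $C^t$ for every $t<r$, such that
\[
\tilde\alpha_a\circ h=h\circ\beta_a\qquad\text{for all }a\in A.
\]
Given $t<s$, one can make $h$ as $C^t$ close to the identity, and $q|_E$ as close to the identity, as one wishes by decreasing $\varepsilon$.

In particular, $\alpha_A$ is $C^{\infty,s,\infty}$ locally rigid for every $s>1$.
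\end{theorem}

The theorem allows compact factors, infinite center, reducible lattices and arbitrary radicals. To our knowledge the range of $s$ is new even for partially hyperbolic toral automorphisms. The examples of \cite{W} are special cases, with no condition on simple factors.

\begin{corollary}\label{cor:ex}
The conclusion of Theorem \ref{th:main} holds in the following cases.
\begin{enumerate}
\item $G=S\ltimes_\rho V$ and $\Gamma=\Gamma_S\ltimes\Lambda$, where $S$ is semisimple with finite center and no compact factors, $\Gamma_S$ is irreducible, $V$ is simply connected nilpotent (possibly trivial), and $S$ fixes no nonzero vector in $V/[V,V]$. The group $A$ acts by translations and has two linearly independent Lyapunov functionals.
\item $\ZZ^k$ acts by affine maps on a nilmanifold, and its linear part has no nontrivial toral factor on which it is virtually cyclic.
\end{enumerate}
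\end{corollary}

The hypothesis of Theorem \ref{th:main} is used only through the next result.

\begin{theorem}\label{th:mix}
If $\alpha_A$ has no rank one factors, then there are a subgroup $P\cong\ZZ^2$ of $A$ and $C,\gamma>0$ such that for all $\phi,\psi\in C^1(\M)$ and $c\in P$
\begin{equation}\label{eq:EM}
\Big|\int(\phi\circ\alpha_c)\,\psi-\int\phi\int\psi\Big|\leq Ce^{-\gamma|c|}\norm{\phi}_{C^1}\norm{\psi}_{C^1}.
\end{equation}
\end{theorem}

In finite smoothness, both strict inequalities $s>1$ and $t<r$ are needed.

\begin{proposition}\label{po:sharp}
There is a $\ZZ^2$ action by automorphisms of $\TT^{12}$, without rank one factors, that is not $C^{r,r,r}$ locally rigid for any $1\leq r<2$.
\end{proposition}

\begin{remark}
We do not prove $C^{\infty,1,\infty}$ local rigidity, and Proposition \ref{po:sharp} does not disprove it, since its perturbations are not smooth. That endpoint is known in cases covered by the geometric method, and remains open in general. See \cite{DWWX} for related conjectures.
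\end{remark}

\subsection{Proof strategy}
We use the KAM scheme of \cite{DK1}. The linearized equation is solved by summing along an element that nearly annihilates a given Lyapunov functional, as in \cite{FKS,SY}. The forward and backward sums are regular in complementary directions, and they nearly agree by the higher rank trick of \cite{KS1}. From \cite{W} we take the ideas of smoothing only in certain directions, of letting the affine approximations fail to commute, and of controlling that failure by truncating the sums.

The new point is that mixing is used only to discard boundary terms. If the perturbation has size $\epsilon$, we sum for a time comparable to $\log(1/\epsilon)$. The boundary terms are then negligible in a weak norm that resolves a high power of $\epsilon$. Every other term is estimated in the supremum norm, at the cost of a factor $\epsilon^{-\eta}$ with $\eta$ arbitrarily small. The quadratic error, which is the product of the $C^0$ and $C^1$ norms of the perturbation, is never differentiated. So any H\"older bound on the derivative makes the scheme converge.

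Our estimates are uniform only up to a fixed finite order. We reach higher orders by restarting the scheme at the affine action to which it has converged.

For Theorem \ref{th:mix} we show that $\M$ is a nilmanifold bundle over an arithmetic base. We then apply the equidistribution theorem of Green and Tao \cite{GT} in most fibers. This extends the method of Gorodnik and Spatzier \cite{GS,GS2}, who treated the case of a single nilmanifold.

\subsection{Outline of this paper}
Section \ref{sec:pre} collects known results, and Section \ref{sec:smooth} introduces the smoothing operators and the weak norm. Section \ref{sec:kam} derives Theorem \ref{th:main} from \eqref{eq:EM}. Section \ref{sec:mix}, which is independent of it, proves Theorem \ref{th:mix}. The appendices prove Corollary \ref{cor:ex} and Proposition \ref{po:sharp}.

\section{Preliminaries}\label{sec:pre}

\subsection{H\"older norms}
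Write $\norm{\cdot}_t$ for the $C^t$ norm. Maps into $\X$ are regarded as vector valued through a fixed embedding. We use the following standard estimates \cite[Appendix A]{Hor}. For $0\leq t\leq m$,
\begin{equation}\label{eq:int}
\norm{w}_t\leq C\norm{w}_0^{1-t/m}\norm{w}_m^{t/m}.
\end{equation}
For $t\geq1$,
\begin{equation}\label{eq:tame}
\norm{F\circ F'}_t\leq C(1+\norm{F}_t+\norm{F'}_t),\qquad\norm{F^{-1}}_t\leq C(1+\norm{F}_t),
\end{equation}
where $C$ depends on $t$ and on bounds for the $C^1$ norms of the maps that appear.

\subsection{Useful results}
These are needed only in Section \ref{sec:mix}.

\begin{theorem}\label{th:struct}
Let $R$ be the solvable radical of $G$.
\begin{enumerate}
\item \textup{(Borel, Dani \cite{Dani})} For every finite dimensional representation $\rho$ of $G$, the Zariski closure of $\rho(\Gamma)$ contains each unipotent one-parameter subgroup of $\rho(G)$.
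\item \textup{(Auslander \cite[Theorem 8.24]{Rag})} The closure of the image of $\Gamma$ in $G/R$ has solvable identity component.
\item \textup{(Mostow \cite[Theorem 3.3]{Rag})} A lattice in a simply connected solvable Lie group meets the nilradical in a lattice.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:arith}
\begin{enumerate}
\item \textup{(Margulis \cite[Chapters VIII, IX]{Mar})} Let $S$ be connected, semisimple and center-free, without compact factors and of real rank at least two. Every irreducible lattice in $S$ is commensurable with the image of $\mathbf G(\ZZ)$ under a surjection $\mathbf G(\RR)\to S$ with compact kernel, where $\mathbf G$ is simply connected and almost $\QQ$-simple. Every finite dimensional real representation of a finite index subgroup of $\mathbf G(\ZZ)$ agrees, on a further subgroup of finite index, with an algebraic representation of $\mathbf G(\RR)$.
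\item \textup{(Starkov \cite{Sta})} Let $\Delta$ be a lattice in a connected semisimple Lie group $H$. Suppose no epimorphism from $H$ to a group locally isomorphic to $SO(n,1)$ or $SU(n,1)$ maps $\Delta$ to a lattice. Then $\mathrm{Hom}(\Delta,\RR)=0$.
\end{enumerate}
\end{theorem}

An action has a \emph{spectral gap} if its representation on the $L^2$ functions of integral zero has no almost invariant vectors.

\begin{theorem}\label{th:gap}
\begin{enumerate}
\item \textup{(Clozel \cite{Clo})} For $\mathbf G$ as above, each noncompact simple factor of $\mathbf G(\RR)$ has a spectral gap on $\mathbf G(\RR)/\mathbf G(\ZZ)$.
\item \textup{(Furman, Shalom; see \cite[Lemma 3.1]{KM3})} A spectral gap passes to any equivariant finite cover on which the action is ergodic.
\item \textup{(\cite{KS1}, \cite[\S2.4]{KM1})} Let $S$ be connected and semisimple, with finite center and no compact factors. Let $\pi$ be a unitary representation in which no simple factor has almost invariant vectors. Then there are $C,\gamma,m>0$ such that $|\langle\pi(g)v,w\rangle|$ is at most $C\norm{\Ad_g}^{-\gamma}$ times the product of the Sobolev norms of order $m$ of $v$ and $w$.
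\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem 2.1]{GS}}, based on \cite{GT}]\label{th:GT}
Let $V/\Lambda$ be a compact nilmanifold, $\mathfrak v=\mathrm{Lie}(V)$, and let $W_\ZZ^*$ be the lattice of linear forms on $\mathfrak v/[\mathfrak v,\mathfrak v]$ that are integral on the image of $\Lambda$. Given $j$, there are $C,\ell>0$ such that for all $Y_1,\dots,Y_j\in\mathfrak v$, $T\geq1$ and $0<\delta<\frac12$ one of the following holds.
\begin{enumerate}
\item For every $\phi\in C^1(V/\Lambda)$ of integral zero, the average of $\phi(\exp(\sum x_iY_i)\Lambda)$ over $x\in[0,T]^j$ has modulus at most $C\delta\norm{\phi}_1$.
\item Some $\xi\in W_\ZZ^*\setminus\{0\}$ has $|\xi|\leq C\delta^{-\ell}$ and $|\xi(Y_i)|\leq C\delta^{-\ell}/T$ for all $i$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{see \cite[Proposition 3.4]{KM2}}]\label{th:good}
Consider a finite dimensional normed space of real analytic vector valued functions on $G$, and a compact set $\Omega\subset G$. There are $C,\varsigma>0$ such that $\{g\in\Omega:|F(g)|\leq\lambda\norm{F}\}$ has Haar measure at most $C\lambda^\varsigma$ for every $F\neq0$ in the space and every $\lambda>0$.
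\end{theorem}

\section{Directional smoothing operators}\label{sec:smooth}

Fix $r<\infty$, an $\Ad_L$-invariant inner product on $\g$, and a splitting $\g=\g^+\oplus\g^-$ into $\Ad_L$-invariant subspaces. Choose smooth radial functions $\varphi^\pm$ on $\g^\pm$, with small support and integral $1$, whose moments of orders $1,\dots,\lfloor r\rfloor$ vanish. A suitable linear combination of dilates of one bump function will do. For $N\geq1$ and a vector valued function $w$ on $\M$, put
\[
S_N^\pm w(x)=\int_{\g^\pm}\varphi^\pm(Y)\,w(\exp(Y/N)x)\,dY,\qquad S_N=S_N^+S_N^-.
\]
If $\g^\pm=0$, then $S_N^\pm$ is the identity. These operators preserve the integral of $w$. Since $\varphi^\pm$ are radial, they also preserve the relation $w(lx)=\Ad_lw(x)$, $l\in L$.

For $R\geq1$ define the weak norm
\[
[w]_R=\sup\Big\{\Big|\int w\psi\Big|:\ \psi\in C^1(\M),\ \int|\psi|\leq1,\ \norm{\psi}_1\leq R\Big\}.
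\]

\begin{lemma}\label{le:smooth}
The following hold, with constants independent of $N$, $R$ and the affine map $z$.
\begin{enumerate}
\item $\norm{S_Nw}_t\leq C_tN^t\norm{w}_0$ for all $t\geq0$.
\item $\norm{(1-S_N^\pm)(w\circ z)}_0\leq CN^{-t}\norm{dz|_{\g^\pm}}^t\norm{w}_t$ for $0<t\leq r$.
\item $[w]_R\leq\norm{w}_0\leq[w]_R+CR^{-1/(d+1)}\norm{w}_1$.
\item $[w\circ z]_R\leq C(1+\norm{dz^{-1}})[w]_R$ and $[S_N^\pm w]_R\leq C[w]_R$.
\item For any two functions $w^+$ and $w^-$,
\[
[(1-S_N)w^+]_R\leq C\big(\norm{(1-S_N^+)w^+}_0+\norm{(1-S_N^-)w^-}_0+[w^+-w^-]_R\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $(Y,Y')\mapsto\exp(Y')\exp(Y)$ from $\g^+\times\g^-$ to $G$ is a diffeomorphism near $0$. So $S_N$ is convolution with a smooth function on $G$ that is supported in a ball of radius $C/N$ and has $C^m$ norm at most $C_mN^{d+m}$. This proves (1) for integers $t$, and \eqref{eq:int} gives the rest.

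(2) By Taylor's formula along one-parameter subgroups, $w(\exp(Y)y)$ differs from a polynomial in $Y$ of degree $\lfloor t\rfloor$, with constant term $w(y)$, by at most $C|Y|^t\norm{w}_t$. Apply this to $(w\circ z)(\exp(Y/N)x)=w(\exp(dz\,Y/N)z(x))$ and use the vanishing moments.

(3) Test $w$ against a nonnegative bump function of integral $1$, supported in a ball of radius comparable to $R^{-1/(d+1)}$.

(4) Replace $\psi$ by $\psi\circ z^{-1}$, which has the same $L^1$ norm. The operators $S_N^\pm$ are averages of translations by elements of a fixed compact set.

(5) Use (3), (4) and the identity
\[
(1-S_N)w^+=(1-S_N^+)w^++S_N^+(1-S_N^-)w^-+S_N^+(1-S_N^-)(w^+-w^-).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:kam}

In this section we assume only \eqref{eq:EM}. We identify $P$ with $\ZZ^2$, with its Euclidean norm.

\subsection{Basic notations}
Here $\g=\bigoplus\g_\chi$ is the Lyapunov splitting of the restriction of $\alpha_A$ to $P$. It is preserved by $d\alpha_A$ and by $\Ad_L$, and $[\g_\chi,\g_\lambda]\subset\g_{\chi+\lambda}$.

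The Killing form of $\g$ is negative definite on $\mathfrak l$, because $L$ is compact and $\mathfrak l$ contains no nonzero central element. Let $\m$ be the orthogonal complement of $\mathfrak l$ for this form, and set
\[
\m_\chi=\m\cap\g_\chi,\qquad\q=\{Y\in\m_0:\Ad_lY=Y\text{ for all }l\in L\}.
\]
The linear part of an affine map commuting with $L$ fixes $\mathfrak l$ pointwise, so it preserves $\m$. In particular $\m=\bigoplus\m_\chi$. By invariance of the Killing form, the bracket of two $\Ad_L$-fixed vectors lies in $\m$. So $\q$ is a $d\alpha_A$-invariant subalgebra.

We shall work with affine maps
\[
z_c=\exp(y_c)\alpha_c,\qquad y_c\in\q\text{ small}.
\]
They commute with $L$, and their linear parts preserve $\g_\chi$, $\m_\chi$ and $\q$. They need not commute with each other.

\begin{lemma}\label{le:growth}
Fix $a,b\in P$ and $\delta>0$. There is $C$ such that, for all sufficiently small $y_a,y_b\in\q$, all $i,j\in\ZZ$ and all $\lambda$,
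\begin{gather}
\norm{dz_c^j|_{\g_\lambda}}\leq Ce^{j\lambda(c)+\delta|j|},\qquad c=a,b,\label{eq:growth}\\
\Big|\int(\phi\circ z_a^iz_b^j)\,\psi-\int\phi\int\psi\Big|\leq Ce^{2\delta(|i|+|j|)-\gamma|ia+jb|}\norm{\phi}_1\norm{\psi}_1.\label{eq:EM2}
\end{gather}
\end{lemma}

\begin{proof}
In a suitable norm on $\g_\lambda$ we have $\norm{d\alpha_c^{\pm1}}\leq e^{\pm\lambda(c)+\delta/2}$. For small $y_c$ the same holds for $dz_c$ with $\delta$ in place of $\delta/2$, which gives \eqref{eq:growth}. Hence the affine map $\Psi=z_a^iz_b^j\alpha_{ia+jb}^{-1}$ has $\norm{d\Psi}\leq Ce^{2\delta(|i|+|j|)}$. Now apply \eqref{eq:EM} to $\phi\circ\Psi$ and $\psi$.
\end{proof}

Let $\mathcal V$ be the space of continuous maps $w:\M\to\m$ with $w(lx)=\Ad_lw(x)$ for $l\in L$. These are the vector fields on $\X$, and $\q\subset\mathcal V$ consists of constants. Define
\[
\Exp(w):\X\to\X,\quad Lx\mapsto L\exp(w(x))x,\qquad\qquad T_cw=dz_c\cdot(w\circ z_c^{-1}).
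\]
Then $z_c\Exp(w)z_c^{-1}=\Exp(T_cw)$.

Every map that is $C^0$ close to the identity equals $\Exp(w)$ for a unique small $w\in\mathcal V$. For small $w,w'$, the distance $d_{C^0}(\Exp(w),\Exp(w'))$ is comparable to $\norm{w-w'}_0$. In local coordinates, each of $w$ and $\Exp(w)$ is a smooth function of the other and of the base point. So by \eqref{eq:tame}, $1+\norm{w}_t$ and $1+\norm{\Exp(w)}_t$ are comparable for $t\geq1$, as long as one of the two $C^1$ norms is bounded. Finally, the mean value theorem and the Baker--Campbell--Hausdorff formula give
\begin{equation}\label{eq:comp}
d_{C^0}\big(\Exp(w)\Exp(w'),\,\Exp(w+w')\big)\leq C\norm{w}_1\norm{w'}_0.
\end{equation}

\subsection{The perturbation of $\alpha_A$}
Enlarging $E$ only changes $K$ and $\varepsilon$ in \eqref{eq:close}. We therefore take $E$ to be a large box $\{c\in A:|c|_\infty\leq\mathrm{const}\}$.

Fix $1<s\leq r<\infty$. Until the end of Section \ref{sec:iter}, the letter $t$ stands for either $s$ or $r$. We consider a $C^r$ action written in the form
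\begin{equation}\label{eq:form}
\tilde\alpha_c=\Exp(\p_c)\circ z_c,\qquad z_c=\exp(y_c)\alpha_c,\qquad c\in E,
\end{equation}
and numbers $\epsilon>0$ and $K_s,K_r\geq1$ such that
\begin{equation}\label{eq:size}
|y_c|\leq\rho,\quad\norm{\p_c}_0\leq\epsilon\leq\rho,\quad\norm{\p_c}_t\leq K_t,\quad\kappa:=\epsilon^{1-1/s}K_s^{1/s}\leq1.
\end{equation}
Here $\rho>0$ is a small constant. Note that $\kappa\geq\epsilon$, and that $\norm{\p_c}_1\leq C\kappa$ by \eqref{eq:int}. Constants denoted by $C$ never depend on $\tilde\alpha_A$, $y_c$, $\epsilon$, $K_s$ or $K_r$.

Let $\norm{w}_\q$ be the sum of $\norm{w}_0$ and the supremum of the derivatives of $w$ along unit vectors of $\q$.

\begin{lemma}\label{le:cocycle}
For $c,c'\in E$ there is $y\in\q$ such that
\begin{equation}\label{eq:cocycle}
\norm{(1-T_{c'})\p_c-(1-T_c)\p_{c'}-y}_0\leq C\epsilon\kappa.
\end{equation}
Moreover, for all $w\in\mathcal V$ of class $C^1$,
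\begin{equation}\label{eq:comm}
\norm{(T_cT_{c'}-T_{c'}T_c)w}_0\leq C\epsilon\norm{w}_\q.
\end{equation}
\end{lemma}

\begin{proof}
Since $\alpha_A$ is abelian and preserves the subalgebra $\q$, we have $z_{c'}z_c=\exp(y)z_cz_{c'}$ for a small $y\in\q$. The relation $\tilde\alpha_c\tilde\alpha_{c'}=\tilde\alpha_{c'}\tilde\alpha_c$ becomes
\[
\Exp(\p_c)\Exp(T_c\p_{c'})=\Exp(\p_{c'})\Exp(T_{c'}\p_c)\Exp(y).
\]
This first shows that $|y|\leq C\epsilon$. Then \eqref{eq:comp} gives \eqref{eq:cocycle}. Translation by $\exp(y)$ changes a vector field $w$ by at most $C|y|\norm{w}_\q$, which gives \eqref{eq:comm}.
\end{proof}

\subsection{Construction of an approximate solution}
Let $\bar y_c$ be the $\m_0$-component of $\int\p_c$. It is fixed by $\Ad_L$, so it lies in $\q$. The next proposition is the core of the proof.

\begin{proposition}\label{po:lin}
Let $\eta>0$. If $E$ is large enough, there are $\rho,C>0$ such that, whenever \eqref{eq:form} and \eqref{eq:size} hold, some smooth $\Theta\in\mathcal V$ satisfies
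\begin{gather*}
\norm{\Theta}_0\leq C\epsilon^{1-\eta},\qquad\norm{\Theta}_t\leq C\epsilon^{-\eta}K_t,\\
\norm{\p_c-\bar y_c-(1-T_c)\Theta}_0\leq C\epsilon^{1-\eta}\kappa\qquad\text{for all }c\in E.
\end{gather*}
\end{proposition}

\begin{proof}
Fix $\delta>0$, and put
\[
R=\epsilon^{-3(d+1)},\qquad n=\big\lceil\gamma^{-1}\log(R\epsilon^{-2})\big\rceil,\qquad[\,\cdot\,]=[\,\cdot\,]_R.
\]
We write $X\lessapprox Y$ if $X\leq C\epsilon^{-C_0\delta}Y$, where $C$ may depend on $\delta$ but $C_0$ depends only on $d$, $\gamma$ and $r$. Thus $n\lessapprox1$ and $e^{\delta n}\lessapprox1$. At the end we take $\delta=\eta/C_0$. Lemma \ref{le:smooth}(3) reads
\begin{equation}\label{eq:ws}
\norm{w}_0\leq[w]+C\epsilon^3\norm{w}_1.
\end{equation}

The operators $T_c$ preserve the splitting $\m=\bigoplus\m_\chi$. They also preserve the constants and the functions of integral zero. So we may treat each of these components separately.

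Fix $\chi$. By Dirichlet's theorem there is $b\in P\setminus\{0\}$ with $|\chi(b)|\leq\delta$. Rotate $b$ by a right angle, in one direction or the other, to get $a\in P$ with $\chi(a)\leq0$. Then
\begin{equation}\label{eq:orth}
|ia+jb|\geq\max\{|i|,|j|\}.
\end{equation}
We take $E$ large enough to contain $a$ and $b$, and $\rho$ small enough for Lemma \ref{le:growth}, for every $\chi$.

\smallskip
\noindent\emph{Step 1: The constant part.}
Let $p_c$ be the $\m_\chi$-component of $\int\p_c$. If $\chi=0$, then $p_c=\bar y_c$ and there is nothing to solve. Otherwise choose $c_0\in\{a,b\}$ with $\chi(c_0)\neq0$. For small $\rho$, the operator $1-T_{c_0}$ has a bounded inverse on $\m_\chi$. Put $\Theta=(1-T_{c_0})^{-1}p_{c_0}$, so that $|\Theta|\leq C\epsilon$. The vector $y$ in \eqref{eq:cocycle} has no $\m_\chi$-component. So \eqref{eq:cocycle} and \eqref{eq:comm} give
\[
\big|(1-T_{c_0})\big(p_c-(1-T_c)\Theta\big)\big|\leq C\epsilon\kappa,
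\]
and hence $|p_c-(1-T_c)\Theta|\leq C\epsilon\kappa$.

From now on $\p_c$ denotes the $\m_\chi$-component of integral zero. It satisfies the bounds in \eqref{eq:size} up to a constant, and it satisfies \eqref{eq:cocycle} with $y=0$.

\smallskip
\noindent\emph{Step 2: Estimates along orbits.}
Let $w$ take values in $\m_\chi$, and let $0\leq i\leq n$ and $|j|\leq n$. By \eqref{eq:growth}, the choice of $a$ and $b$, and the inclusion $\q\subset\g_0$,
\begin{equation}\label{eq:orbit}
\norm{T_a^iw}_0+\norm{T_b^jw}_0\lessapprox\norm{w}_0,\qquad\norm{T_b^jw}_\q\lessapprox\norm{w}_\q.
\end{equation}
The operator $T_aT_b^j-T_b^jT_a$ is a sum of $|j|$ terms of the form $\pm T_b^{j'}(T_aT_b-T_bT_a)T_b^{j''}$ with $|j'|,|j''|\leq n$. So \eqref{eq:comm} and \eqref{eq:orbit} give
\begin{equation}\label{eq:comm2}
\norm{(T_aT_b^j-T_b^jT_a)w}_0\lessapprox\epsilon\norm{w}_1.
\end{equation}
If $\int w=0$ and $\max\{i,|j|\}=n$, then \eqref{eq:growth}, \eqref{eq:EM2} and \eqref{eq:orth} give
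\begin{equation}\label{eq:bdry}
[T_a^iT_b^jw]\lessapprox Re^{-\gamma n}\norm{w}_1\leq\epsilon\kappa\norm{w}_1.
\end{equation}

\smallskip
\noindent\emph{Step 3: The forward and backward sums nearly agree.}
Set
\[
\Theta^+=\sum_{j=0}^{n-1}T_b^j\p_b,\qquad\Theta^-=-\sum_{j=1}^{n}T_b^{-j}\p_b,\qquad D=\Theta^+-\Theta^-.
\]
By \eqref{eq:orbit}, $\norm{\Theta^+}_0\lessapprox\epsilon$. We claim that
\begin{equation}\label{eq:D}
[D]\lessapprox\epsilon\kappa.
\end{equation}
Write $w\approx w'$ if $\norm{w-w'}_0\lessapprox\epsilon\kappa$. Then
\[
(1-T_a)D\overset{(1)}{\approx}\sum_{j=-n}^{n-1}T_b^j(1-T_a)\p_b\overset{(2)}{\approx}\sum_{j=-n}^{n-1}T_b^j(1-T_b)\p_a=T_b^{-n}\p_a-T_b^n\p_a.
\]
Here (1) follows from \eqref{eq:comm2}, and (2) from \eqref{eq:cocycle} and \eqref{eq:orbit}. Using \eqref{eq:orbit} once more,
\[
D=\sum_{i=0}^{n-1}T_a^i(1-T_a)D+T_a^nD\approx\sum_{i=0}^{n-1}T_a^i(T_b^{-n}-T_b^n)\p_a+\sum_{j=-n}^{n-1}T_a^nT_b^j\p_b.
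\]
The estimate \eqref{eq:bdry} applies to each of the $4n$ terms on the right. This proves \eqref{eq:D}.

\smallskip
\noindent\emph{Step 4: Construction of $\Theta$.}
Apply Section \ref{sec:smooth} to the splitting
\[
\g^+=\bigoplus_{\lambda(b)\geq0}\g_\lambda,\qquad\g^-=\bigoplus_{\lambda(b)<0}\g_\lambda.
\]
By \eqref{eq:growth}, $\norm{dz_b^{\mp j}|_{\g^\pm}}\lessapprox1$ for $0\leq j\leq n$. So Lemma \ref{le:smooth}(2) gives
\[
\norm{(1-S_N^\pm)\Theta^\pm}_0\lessapprox N^{-t}K_t.
\]
By Lemma \ref{le:smooth}(5) and \eqref{eq:D},
\begin{equation}\label{eq:approx}
[(1-S_N)\Theta^+]\lessapprox N^{-t}K_t+\epsilon\kappa\qquad\text{for all }N\geq1.
\end{equation}
Let $I\geq0$ be the largest integer such that $2^{-It}K_t\geq\epsilon\kappa$ for both $t=s$ and $t=r$. Since $K_s\leq\epsilon^{1-s}$ and $\kappa\geq\epsilon$, we have $2^I\leq\epsilon^{-2}$. Define
\[
\Theta=S_{2^I}\Theta^+.
\]
This is a smooth element of $\mathcal V$ with values in $\m_\chi$ and integral zero, and $\norm{\Theta}_0\lessapprox\epsilon$. By the maximality of $I$, one of the two estimates \eqref{eq:approx} gives
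\begin{equation}\label{eq:tail}
[\Theta^+-\Theta]\lessapprox\epsilon\kappa.
\end{equation}

\smallskip
\noindent\emph{Step 5: Regularity of $\Theta$.}
For $1\leq i\leq I$ put $w_i=(S_{2^i}-S_{2^{i-1}})\Theta^+$. By \eqref{eq:approx} and the choice of $I$, we have $[w_i]\lessapprox2^{-it}K_t$. By Lemma \ref{le:smooth}(1), $\norm{w_i}_1\lessapprox2^i\epsilon\leq\epsilon^{-1}$. So \eqref{eq:ws} gives
\[
\norm{w_i}_0\lessapprox2^{-it}K_t.
\]
Take $m=r/\delta$. Lemma \ref{le:smooth}(1) also gives $\norm{w_i}_m\lessapprox2^{im}$. By \eqref{eq:int},
\[
\norm{w_i}_t\lessapprox(2^{-it}K_t)^{1-t/m}\,2^{it}=K_t\,(2^{-it}K_t)^{-t/m}\leq K_t\,\epsilon^{-2\delta}.
\]
Now $\Theta=S_1\Theta^++\sum_{i=1}^Iw_i$, with $\norm{S_1\Theta^+}_t\lessapprox1$ and $I\lessapprox1$. Therefore $\norm{\Theta}_t\lessapprox K_t$. By \eqref{eq:int}, also $\norm{\Theta}_1\lessapprox\kappa$.

\smallskip
\noindent\emph{Step 6: The error.}
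Put $\mathcal R_c=\p_c-(1-T_c)\Theta$. It has integral zero, and $\norm{\mathcal R_c}_1\lessapprox1$. By \eqref{eq:ws} it suffices to prove that $[\mathcal R_c]\lessapprox\epsilon\kappa$. For $c=b$ we have
\[
\mathcal R_b=T_b^n\p_b+(1-T_b)(\Theta^+-\Theta),
\]
so the bound follows from \eqref{eq:bdry}, \eqref{eq:tail} and Lemma \ref{le:smooth}(4). Thus $\mathcal R_b\approx0$.

For any $c\in E$, Lemma \ref{le:cocycle} and the bound $\norm{\Theta}_1\lessapprox\kappa$ now give
\[
(1-T_b)\mathcal R_c\approx(1-T_c)\mathcal R_b\approx0.
\]
Hence, by \eqref{eq:orbit},
\[
\mathcal R_c=\sum_{j=0}^{n-1}T_b^j(1-T_b)\mathcal R_c+T_b^n\mathcal R_c\approx T_b^n\mathcal R_c,
\]
and \eqref{eq:bdry} gives $[\mathcal R_c]\lessapprox\epsilon\kappa$. Adding the solutions for all components completes the proof.
\end{proof}

\subsection{Iterative step and error estimate}

\begin{proposition}\label{po:step}
In the setting of Proposition \ref{po:lin}, suppose that $\epsilon^{-\eta}\kappa$ is sufficiently small. Then $h=\Exp(\Theta)$ is a smooth diffeomorphism with
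\[
\norm{h-\id}_0\leq C\epsilon^{1-\eta},\qquad\norm{h-\id}_1\leq C\epsilon^{-\eta}\kappa,\qquad\norm{h}_t\leq C\epsilon^{-\eta}K_t.
\]
For $c\in E$ we have $h^{-1}\tilde\alpha_ch=\Exp(\p_c')\exp(y_c')\alpha_c$, where $y_c'\in\q$ and
\[
|y_c'-y_c|\leq C\epsilon,\qquad\norm{\p_c'}_0\leq C\epsilon^{1-\eta}\kappa,\qquad\norm{\p_c'}_t\leq C\epsilon^{-\eta}K_t.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:int}, $\norm{\Theta}_1\leq C\epsilon^{-\eta}\kappa$. This gives the assertions about $h$, and a uniform $C^1$ bound for $h^{-1}$. Define $y_c'$ by $\exp(y_c')=\exp(\bar y_c)\exp(y_c)$, and let $z_c'=\exp(y_c')\alpha_c$. Then
\[
\tilde\alpha_ch=\Exp(\p_c)\Exp(T_c\Theta)z_c,\qquad hz_c'=\Exp(\Theta)\Exp(\bar y_c)z_c.
\]
By \eqref{eq:comp}, the $C^0$ distance between these two maps is at most
\[
C\big(\norm{\p_c-\bar y_c-(1-T_c)\Theta}_0+\kappa\norm{\Theta}_0+\epsilon\norm{\Theta}_1\big)\leq C\epsilon^{1-\eta}\kappa.
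\]
Composing with $h^{-1}$ gives the bound on $\norm{\p_c'}_0$. All the maps involved are bounded in $C^1$, so \eqref{eq:tame} gives the bound on $\norm{\p_c'}_t$.
\end{proof}

\subsection{The iterative process and convergence}\label{sec:iter}

\begin{proposition}\label{po:finite}
Let $1<s\leq r<\infty$, $0<\omega<s-1$ and $K,\zeta>0$. There is $\varepsilon>0$ such that every $C^r$ action satisfying \eqref{eq:close} has the form $\tilde\alpha_a=h\beta_ah^{-1}$, where:
\begin{enumerate}
\item $h$ is a $C^{r-\omega}$ diffeomorphism with $\norm{h-\id}_{s-\omega}\leq\zeta$;
\item $\beta_a=q(a)\alpha_a$ is an affine action, $q(a)\in Z(L)$, and $q(a)$ is $\zeta$-close to the identity for $a\in E$;
\item $\beta_A$ satisfies \eqref{eq:EM}, with the same $P$ and other constants.
\end{enumerate}
\end{proposition}

\begin{proof}
Put
\[
\theta=\frac{s-1}{4s},\qquad\nu=\min\Big\{\frac\theta2,\frac{\omega}{4r}\Big\},\qquad\eta=\frac{\theta\nu}{2},\qquad\epsilon_{n+1}=\epsilon_n^{1+\theta}.
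\]
Write $\tilde\alpha_A$ in the form \eqref{eq:form} with $y_c=0$ and $\norm{\p_c}_0\leq\epsilon_0=C\varepsilon$. Let $B_t\geq1$ bound $\norm{\p_c}_t$ and $\norm{\id}_t$. We can take $B_s$ to depend only on $K$, so we may assume that $B_s\leq\epsilon_0^{-\nu}$. No condition is placed on $B_r$ when $r>s$.

We construct diffeomorphisms $\Phi_0=\id$ and $\Phi_{n+1}=\Phi_n\circ h_n$ such that
\[
\Phi_n^{-1}\tilde\alpha_c\Phi_n=\Exp(\p_c^{(n)})\exp(y_c^{(n)})\alpha_c,\qquad c\in E,
\]
with
\begin{equation}\label{eq:ind}
\norm{\p_c^{(n)}}_0\leq\epsilon_n,\qquad\norm{\p_c^{(n)}}_t,\ \norm{\Phi_n}_t\leq B_t\epsilon_n^{-\nu},
\end{equation}
and with $|y_c^{(j+1)}-y_c^{(j)}|\leq C\epsilon_j$ and $\norm{h_j-\id}_1\leq\epsilon_j^\theta$ for $j<n$.

Suppose this has been done up to $n$. For small $\epsilon_0$, the last two conditions give $|y_c^{(n)}|\leq\rho$ and a uniform $C^1$ bound for $\Phi_n$. Take $\epsilon=\epsilon_n$ and $K_t=B_t\epsilon_n^{-\nu}$ in \eqref{eq:size}. Then
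\[
\kappa\leq\epsilon_n^{4\theta-2\nu}\leq\epsilon_n^{3\theta}.
\]
So Proposition \ref{po:step} applies, and produces $h_n$ with $\norm{h_n-\id}_1\leq\epsilon_n^\theta$. Together with \eqref{eq:tame} it gives
\begin{gather*}
\norm{\p_c^{(n+1)}}_0\leq C\epsilon_n^{1-\eta+3\theta}\leq\epsilon_{n+1},\\
\norm{\p_c^{(n+1)}}_t,\ \norm{\Phi_{n+1}}_t\leq CB_t\epsilon_n^{-\nu-\eta}\leq B_t\epsilon_n^{-\nu-2\eta}=B_t\epsilon_{n+1}^{-\nu}.
\end{gather*}
The smallness required of $\epsilon_0$ depends neither on $n$ nor on $B_r$. This closes the induction.

We have $\norm{\Phi_{n+1}-\Phi_n}_0\leq C\epsilon_n^{3/4}$ and $\norm{\Phi_{n+1}-\Phi_n}_t\leq2B_t\epsilon_n^{-5\nu/4}$. Since $\omega/t\geq4\nu$, \eqref{eq:int} yields
\[
\norm{\Phi_{n+1}-\Phi_n}_{t-\omega}\leq CB_t\epsilon_n^\nu.
\]
So $\Phi_n$ converges in $C^{r-\omega}$ to a map $h$ with $\norm{h-\id}_{s-\omega}\leq CB_s\epsilon_0^\nu$. This proves (1). Also $y_c^{(n)}$ converges to some $y_c\in\q$ with $|y_c|\leq C\epsilon_0$, and $\tilde\alpha_ch=h\beta_c$ on $\X$, where $\beta_c=\exp(y_c)\alpha_c$.

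If $c$, $c'$ and $c+c'$ lie in $E$, the maps $\beta_c\beta_{c'}$ and $\beta_{c+c'}$ of $\M$ differ by a translation $\exp(y)$ with $y\in\q$ small. This translation is trivial on $\X$, so $y=0$. Since $E$ is a box, these relations define the group $A$. Hence $\beta$ extends to an action on $\M$. It is continuous because $h^{-1}\tilde\alpha_Ah$ is, and (2) follows. Finally, (3) follows from \eqref{eq:EM2}, applied to a basis of $P$ with $\delta=\gamma/8$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{th:main}}
Fix $1<t_0<t_1<s$ and a small $\zeta>0$. Proposition \ref{po:finite}, with $r=s$ and $\omega=s-t_1$, provides $\varepsilon$. It also provides a $C^{t_1}$ conjugacy $h_1$ from an affine action $\beta^1$ to $\tilde\alpha_A$, with $\norm{h_1-\id}_{t_1}\leq\zeta$.

Now let $\tilde\alpha_A$ be $C^r$, where $s\leq r\leq\infty$. Extend $t_0,t_1$ to a strictly increasing sequence $t_j\to r$. We construct $C^{t_j}$ diffeomorphisms $h_j$ and affine actions $\beta^j$ satisfying \eqref{eq:EM} such that
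\[
\tilde\alpha_ah_j=h_j\beta_a^j,\qquad\norm{h_{j+1}-h_j}_{t_{j-1}}\leq2^{-j}\zeta,
\]
and such that, for $a\in E$, the maps $\beta_a^{j+1}$ and $\beta_a^j$ differ by an element of $Z(L)$ within $2^{-j}\zeta$ of the identity.

Suppose $h_j$ and $\beta^j$ are given. By mollification, choose smooth diffeomorphisms $g_i$ that are bounded in $C^{t_j}$ and tend to $h_j$ in $C^1$. The actions $g_i^{-1}\tilde\alpha_Ag_i$ are $C^r$. On $E$ they are bounded in $C^{t_j}$ and tend to $\beta^j$ in $C^0$.

Apply Proposition \ref{po:finite} to $\beta^j$ in place of $\alpha_A$, with $(s,r)=(t_j,t_{j+2})$. Take $\omega$ so small that $t_j-\omega>t_{j-1}$ and $t_{j+2}-\omega\geq t_{j+1}$. For large $i$ we obtain $C^{t_{j+1}}$ diffeomorphisms $f_i$ that tend to $\id$ in $C^{t_j-\omega}$. They conjugate $g_i^{-1}\tilde\alpha_Ag_i$ to affine actions that satisfy \eqref{eq:EM} and tend to $\beta^j$. The maps $g_if_i$ are bounded in $C^{t_j-\omega}$ and tend to $h_j$ in $C^0$, hence in $C^{t_{j-1}}$. So $h_{j+1}=g_if_i$ has the required properties when $i$ is large.

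The sequence $h_j$ converges in $C^t$ for every $t<r$. Its limit $h$ satisfies $\norm{h-\id}_{t_0}\leq C\zeta$, so it is a diffeomorphism. The actions $\beta^j$ converge to an affine action $\beta_a=q(a)\alpha_a$, and $\tilde\alpha_ah=h\beta_a$. Since $t_0<s$ and $\zeta$ were arbitrary, Theorem \ref{th:main} follows from Theorem \ref{th:mix}.\qed

\section{Proof of Theorem \ref{th:mix}}\label{sec:mix}

The notation of this section is independent of that of Section \ref{sec:kam}. The group $L$ plays no role, so we may assume that $G$ is simply connected. By mollification it suffices to prove \eqref{eq:EM} with $C^m$ norms on the right, for some $m$.

\subsection{Choice of $P$}
Taking $N$ trivial in Definition \ref{de:rank}, we see that there are two linearly independent Lyapunov functionals. Choose a subgroup $P\cong\ZZ^2$ of $\ZZ^{k+l}\subset A$ on which every independent pair of Lyapunov functionals remains independent. This only requires finitely many nonzero polynomials not to vanish at a basis of $P$.

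For $0\neq\tau\in P\otimes\RR$, let $N_\tau$ be the connected normal subgroup whose Lie algebra is the ideal generated by the $\g_\chi$ with $\chi(\tau)\neq0$. The functionals on the quotient vanish at $\tau$, so they are pairwise proportional. Hence $N_\tau\Gamma$ is dense in $G$. In particular:

\begin{itemize}
\item[$(*)$] Let $G\to G'$ be a surjective homomorphism whose kernel has $d\alpha_P$-invariant Lie algebra. If the image of $\Gamma$ is not dense, then for each $\tau\neq0$ some Lyapunov functional on $\mathrm{Lie}(G')$ is nonzero at $\tau$.
\end{itemize}

Both statements remain true when $P$ is replaced by a subgroup of finite index.

\subsection{The semisimple quotient}
Let $R$ be the solvable radical of $G$. Write $H=G/R=K\times S$, where $K$ is compact and $S$ has no compact factors. Let $\Delta$ be the image of $\Gamma$ in $H$.

The automorphism group of $\mathrm{Lie}(K)$ is compact, so by $(*)$ the image of $\Delta$ in $K$ is dense. Together with Theorem \ref{th:struct}(1), this shows that
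\begin{equation}\label{eq:BD}
\Delta\text{ is Zariski dense in every finite dimensional representation of }H.
\end{equation}
The identity component of $\overline\Delta$ is solvable by Theorem \ref{th:struct}(2) and normal by \eqref{eq:BD}, so it is trivial. Thus $\Delta$ is a cocompact lattice in $H$, and $\Gamma\cap R$ is a cocompact lattice in $R$. Put $\mathcal B=H/\Delta$.

By \eqref{eq:BD} the normalizer of $\Delta$ is discrete, so it contains $\Delta$ with finite index. In particular $\Delta$ contains a finite index subgroup of the center of $H$. Inner automorphisms have finite index in $\mathrm{Aut}(H)$, so conjugations by elements of $\Delta$ have finite index among the automorphisms preserving $\Delta$. After passing to a finite index subgroup of $P$, we can therefore write
\begin{equation}\label{eq:trans}
\alpha_c(x\Gamma)=g_c\sigma_c(x)\Gamma,\qquad c\in P,
\end{equation}
where $\sigma_c$ preserves $\Gamma$ and induces the identity on $H$. So $\alpha_c$ acts on $\mathcal B$ as the translation by $g_c$.

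\begin{lemma}\label{le:base}
The group $\Delta$ has finite abelianization, and \eqref{eq:EM} holds on $\mathcal B$.
\end{lemma}

\begin{proof}
If $S$ is trivial, then $\Delta$ is discrete and dense in $K$, so $H$ is trivial. Assume it is not. The image of $\Delta$ in the adjoint group of $S$ is a lattice. It is commensurable with a product of irreducible lattices in factors $S_i^{\mathrm{ad}}$, where $S=\prod S_i$ \cite[Theorem 5.22]{Rag}.

By $(*)$, the Lyapunov functionals on $\mathfrak s_i=\mathrm{Lie}(S_i)$ have no common zero $\tau\neq0$. Counted with multiplicity, they sum to zero. Hence for some $c_1>0$
\begin{equation}\label{eq:proper}
\norm{\Ad_{g_c}|_{\mathfrak s_i}}\geq e^{c_1|c|},\qquad c\in P.
\end{equation}
The hyperbolic parts of the commuting maps $\Ad_{g_c}|_{\mathfrak s_i}$ lie in one split Cartan subgroup. So $S_i$ has real rank at least two. Since $\Delta$ is finitely generated, Theorem \ref{th:arith}(2) now gives the first assertion.

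The image of $\Delta$ in $H^{\mathrm{ad}}$ meets $K^{\mathrm{ad}}$ in a finite subgroup, which is normal by density and so is trivial. This image is therefore the graph of a homomorphism from a lattice in $S^{\mathrm{ad}}$ to $K^{\mathrm{ad}}$, with dense image. Apply Theorem \ref{th:arith}(1) to each irreducible factor. We obtain a surjection $\prod\mathbf G_i(\RR)\to H^{\mathrm{ad}}$ that carries a product of finite index subgroups $\Gamma_i\subset\mathbf G_i(\ZZ)$ onto a finite index subgroup of the image of $\Delta$.

Let $H_i^{\mathrm{ad}}$ and $\bar\Gamma_i$ be the images of $\mathbf G_i(\RR)$ and $\Gamma_i$. Correspondingly $H=\prod H_i$, where $H_i$ is the product of $S_i$ and a compact group. Let $\Delta_i$ consist of the elements of $\Delta\cap H_i$ that map into $\bar\Gamma_i$. Then $\prod H_i/\Delta_i$ is a finite cover of $\mathcal B$. In the diagram
\[
\mathbf G_i(\RR)/\mathbf G_i(\ZZ)\longleftarrow\mathbf G_i(\RR)/\Gamma_i\longrightarrow H_i^{\mathrm{ad}}/\bar\Gamma_i\longleftarrow H_i/\Delta_i
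\]
the outer arrows are finite covers, and the middle one is a factor map.

Let $J$ be a simple factor of $S_i$. Since $J$ is normal, it is ergodic on one of these spaces exactly when its product with the lattice is dense. This property passes to finite index subgroups of the lattice, because the ambient groups are connected. So Theorem \ref{th:gap}(1) and (2) show that $J$ has a spectral gap on $H_i/\Delta_i$.

The group $S_i$ acts on $H_i/\Delta_i$ through a quotient with finite center, and the compact factor of $H_i$ acts boundedly on $C^m$. So Theorem \ref{th:gap}(3) and \eqref{eq:proper} give exponential decay of correlations for $g_c$ on each $H_i/\Delta_i$. A function of integral zero on the product is a sum of functions each of which has integral zero in one variable. Hence the decay holds on the product, and therefore on $\mathcal B$.
\end{proof}

\subsection{The radical}

\begin{lemma}\label{le:torus}
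Let $N\subset R$ be a closed connected normal subgroup of $G$ that meets $\Gamma$ in a lattice and has $d\alpha_P$-invariant Lie algebra. Suppose that $G/N\cong H\times\RR^j$ with $j\geq1$. Then for each $\tau\neq0$ some Lyapunov functional on $\RR^j$ is nonzero at $\tau$.
\end{lemma}

\begin{proof}
The image of $\Gamma\cap R$ is a lattice $\Lambda'$ in $\RR^j$. Projection to $\RR^j$ induces a homomorphism $\Delta\to\RR^j/\Lambda'$, whose image is finite by Lemma \ref{le:base}. So the image of $\Gamma$ in $\RR^j$ is discrete, and $(*)$ applies.
\end{proof}

Let $V$ be the nilradical of $G$, with Lie algebra $\mathfrak v$. By Theorem \ref{th:struct}(3), $\Lambda=\Gamma\cap V$ is a lattice in $V$. Every derivation of $\g$ maps $\mathrm{Lie}(R)$ into $\mathfrak v$. This has two consequences. First, $G/V\cong H\times(R/V)$, where $R/V$ is a vector group. Second, $\mathrm{Aut}(\g)$, which has finitely many components, acts on $R/V$ through a finite group. By Lemma \ref{le:torus}, $R=V$. Thus $\M\to\mathcal B$ is a bundle with fiber the nilmanifold $V/\Lambda$. If $V$ is trivial we are done, so assume it is not.

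\subsection{A Diophantine estimate}
Let $W=\mathfrak v/[\mathfrak v,\mathfrak v]$, with the lattice $W_\ZZ$ determined by $\Lambda$. The group $G$ acts on $W$ through a representation $\rho$ of $H$, and $\rho(\Delta)$ preserves $W_\ZZ$. By \eqref{eq:trans}, $d\alpha_c$ acts on $W$ as $\rho(g_c)\sigma_c$, where $\sigma_c$ preserves $W_\ZZ$ and commutes with $\rho(H)$.

Fix $\tau\neq0$. Let $\mathfrak v^+$ be the sum of the Lyapunov spaces in $\mathfrak v$ with $\chi(\tau)>0$, and let $W^+$ be its image in $W$. Let $W'$ be the span of $\rho(H)W^+$.

\begin{lemma}\label{le:dio}
There are $c_2,\mu>0$ such that $\norm{\xi|_{W'}}\geq c_2|\xi|^{-\mu}$ for all nonzero $\xi\in W_\ZZ^*$.
\end{lemma}

\begin{proof}
\emph{Step 1: $W'$ is defined over $\overline\QQ$.}
Choose $c\in P$ at which distinct Lyapunov functionals of $P$ take distinct values. Then $W^+\otimes\CC$ is a sum of generalized eigenspaces of $\rho(g_c)\sigma_c$.

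Decompose $W\otimes\CC$ into the intersections $U$ of the $H$-isotypic components with the generalized eigenspaces of $\sigma_c$. By \eqref{eq:BD}, the algebra spanned by $\rho(H)$ is defined over $\QQ$. So each $U$ is defined over $\overline\QQ$.

Write $U=U_1\otimes U_2$, where $H$ acts irreducibly on $U_1$, and $\sigma_c$ acts on $U_2$ with a single eigenvalue. Each generalized eigenspace of $\rho(g_c)\sigma_c$ in $U$ has the form $U_1'\otimes U_2$, so it generates $U$ under $H$. Hence $W'\otimes\CC$ is a sum of some of the spaces $U$.

\smallskip
\noindent\emph{Step 2: $W'$ lies in no proper rational subspace.}
Let $W''$ be the smallest rational subspace containing $W'$. The space $W'$ is invariant under $\rho(H)$ and $d\alpha_P$, hence under every $\sigma_c$. So $W''$ is invariant under $\rho(\Delta)$ and every $\sigma_c$. By \eqref{eq:BD} it is invariant under $\rho(H)$ and $d\alpha_P$.

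On $\bar W=W/W''$ every Lyapunov functional satisfies $\chi(\tau)\leq0$. Each $d\alpha_c$ has determinant $\pm1$ there, so all these functionals vanish at $\tau$. Now $\g_\chi$ maps $\bar W_\lambda$ into $\bar W_{\lambda+\chi}$. It follows that $N_\tau$ acts trivially on $\bar W$. Since $N_\tau\Gamma$ is dense and $\Gamma$ acts on $\bar W$ by integer matrices, $G$ acts trivially on $\bar W$.

Let $N\subset V$ be the connected subgroup whose Lie algebra is the preimage of $W''$. It is rational, so it meets $\Lambda$ in a lattice, and $G/N\cong H\times\bar W$. Lemma \ref{le:torus} forces $\bar W=0$.

\smallskip
\noindent\emph{Step 3.}
Take a basis of $W'\otimes\CC$ whose coordinates are algebraic integers in one number field. By Step 2, a nonzero $\xi\in W_\ZZ^*$ is nonzero on some basis vector. Its value there is an algebraic integer all of whose conjugates are $O(|\xi|)$, and whose norm is at least $1$ in modulus. This proves the lemma.
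\end{proof}

\subsection{Mixing along the fibers}
Write $\phi$ as the sum of its average over the fibers of $\M\to\mathcal B$ and a remainder. Lemma \ref{le:base} handles the average. So assume that $\phi$ has integral zero on every fiber.

Fix $\tau\neq0$, a basis $Y_1,\dots,Y_j$ of $\mathfrak v^+$, and a compact set $\Omega\subset G$ with $\Omega\Gamma=G$. For $T\geq1$ let $\phi_T(y)$ be the average of $\phi(\exp(\sum x_iY_i)y)$ over $x\in[0,T]^j$. We claim that for some $\varsigma'>0$
\begin{equation}\label{eq:equi}
\int|\phi_T|\leq CT^{-\varsigma'}\norm{\phi}_1.
\end{equation}

For $g\in\Omega$ we have $\exp(Y)g\Gamma=g\exp(\Ad_g^{-1}Y)\Gamma$. Apply Theorem \ref{th:GT} to the function $v\Lambda\mapsto\phi(gv\Gamma)$ and the vectors $\Ad_g^{-1}Y_i$. It gives $|\phi_T(g\Gamma)|\leq C\delta\norm{\phi}_1$, unless some nonzero $\xi\in W_\ZZ^*$ satisfies
\[
|\xi|\leq C\delta^{-\ell},\qquad|F_\xi(g)|\leq C\delta^{-\ell}/T,\qquad\text{where }F_\xi(g)=\xi\circ\rho(g)^{-1}|_{W^+}.
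\]
The functions $F_\xi$, $\xi\in W^*$, form a finite dimensional space of analytic functions on $G$. We have $F_\xi=0$ exactly when $\xi|_{W'}=0$, so $\norm{\xi|_{W'}}$ is a norm on this space. By Theorem \ref{th:good} and Lemma \ref{le:dio}, the exceptional $g\in\Omega$ have total measure at most
\[
C\delta^{-\ell\dim W}\big(\delta^{-\ell(1+\mu)}/T\big)^\varsigma.
\]
This is at most $C\delta$ if $\delta=T^{-\varsigma'}$ with $\varsigma'$ small. So \eqref{eq:equi} holds for large $T$, and for bounded $T$ it is trivial.

There are an open cone around $\tau$ and $c_3>0$ such that $\norm{d\alpha_c^{-1}|_{\mathfrak v^+}}\leq Ce^{-2c_3|c|}$ for all $c\in P$ in that cone. For such $c$ put $T=e^{c_3|c|}$. For $Y=\sum x_iY_i$ with $x\in[0,T]^j$ we then have $|d\alpha_c^{-1}Y|\leq C/T$. By invariance of the measure,
\[
\int(\phi\circ\alpha_c)\,\psi=\int\phi(\exp(Y)y)\,\psi\big(\exp(d\alpha_c^{-1}Y)\alpha_c^{-1}y\big)\,dy.
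\]
Averaging over $x$ and using \eqref{eq:equi}, we get
\[
\Big|\int(\phi\circ\alpha_c)\,\psi\Big|\leq\norm{\psi}_0\int|\phi_T|+CT^{-1}\norm{\phi}_0\norm{\psi}_1\leq C(T^{-\varsigma'}+T^{-1})\norm{\phi}_1\norm{\psi}_1.
\]
Finitely many such cones cover $P\setminus\{0\}$. This proves Theorem \ref{th:mix}.\qed

\appendix

\section{Proof of Corollary \ref{cor:ex}}

Let $N$ be a connected invariant normal subgroup such that the Lyapunov functionals on $\g/\mathfrak n$ span a space of dimension at most one. Put $F=\overline{N\Gamma}$. We must show that $F=G$.

(1) The weights of a representation of $S$ lie in the span of the roots. So the Lyapunov functionals on $\g/\mathfrak v$ already span a space of dimension at least two, and $\mathfrak n\not\subset\mathfrak v$. By Levi's theorem, $N$ then contains a simple factor of $S$. Since $\Gamma_S$ is irreducible, $F$ contains $S$.

The image of $F\cap V$ in $W=V/[V,V]$ is a closed $S$-invariant subgroup containing a lattice. In the quotient of $W$ by the identity component of this subgroup, the connected group $S$ preserves a lattice, so it acts trivially. By complete reducibility and the hypothesis on $\rho$, this quotient is zero. So $F\cap V$ maps onto $V/[V,V]$. Hence it equals $V$, and $F=G$.

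(2) If $F\neq G$, then the image of $F$ in the maximal toral quotient is a proper closed subgroup. So the linear part has a nontrivial toral factor on which all Lyapunov functionals are proportional, and we may take this factor irreducible over $\QQ$. On it $\ZZ^k$ acts by units of a number field, and their logarithmic embedding has rank at most one. By Kronecker's theorem this action is virtually cyclic, contrary to the hypothesis.\qed

\section{Proof of Proposition \ref{po:sharp}}

The construction is in the spirit of the classical examples of $C^1$ germs that are not $C^1$ linearizable.

By \cite{DK1} there is an irreducible $\ZZ^2$ action by automorphisms of $\TT^6$ with no rank one factors and no Anosov elements. It is semisimple, so it acts on its zero Lyapunov space $E^0\neq0$ by isometries of some Euclidean norm. Let $x\mapsto x^0$ be the equivariant projection to $E^0$. Let $\alpha_A$ be the diagonal action on $\TT^6\times\TT^6$, which also has no rank one factors.

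Fix $1\leq r<2$ and put $p(x)=|x^0|^{r-1}x^0$. This map is $C^r$, homogeneous of degree $r$ and equivariant. Multiplying by a smooth cutoff, we obtain a continuous map $\psi:\TT^6\to E^0$ that is $C^r$ away from $0$ and satisfies
\[
\psi(x)=p(x)\log\log(1/|x|)\qquad\text{near }0.
\]
It is not $C^r$ at $0$, since $|\psi(x)|/|x|^r$ is unbounded along $E^0$.

On the other hand, near $0$ we have $\psi(ax)-a\psi(x)=g_a(x)\,ap(x)$, where
\[
g_a(x)=\log\log(1/|ax|)-\log\log(1/|x|),\qquad|D^jg_a(x)|\leq\frac{C|x|^{-j}}{\log(1/|x|)}\quad(j=0,1,2).
\]
The derivative of $g_ap$ is therefore $o(|x|^{r-1})$. By scaling, it is also $(r-1)$-H\"older on dyadic annuli, with a uniform constant. So $\psi\circ a-a\psi$ is $C^r$ on $\TT^6$.

For $\lambda\neq0$ put $h_\lambda(x,y)=(x,y+\lambda\psi(x))$. The action $\tilde\alpha_a=h_\lambda\alpha_ah_\lambda^{-1}$ is given by
\[
\tilde\alpha_a(x,y)=\big(ax,\ ay+\lambda(\psi(ax)-a\psi(x))\big).
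\]
It is $C^r$, and it tends to $\alpha_A$ in $C^r$ as $\lambda\to0$.

Suppose a homeomorphism $h$ satisfies $\tilde\alpha_ah=h\beta_a$ for an affine action $\beta_A$. Write $h_\lambda^{-1}h=B+w$, with $B\in GL(12,\ZZ)$ and $w$ periodic. The linear part of $\beta_a$ is $B^{-1}\alpha_aB$, so some $\beta_a$ is mixing. Moreover $w\circ\beta_a-\alpha_aw$ is constant. Thus the coordinates of $w$ and the constants span a finite dimensional $\beta_a$-invariant space of functions. By mixing, $w$ is constant. So $h$ is the composition of $h_\lambda$ with an affine map, and it is not $C^r$.\qed

\end{document}
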